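\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\usepackage[margin=1.20in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\Er}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title[Singular sets and stability for the defocusing NLW]{Prescribed singular sets and stability of blow-up\\ for the real-valued defocusing NLW}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study smooth real solutions of $\partial_t^2u-\Delta u+u^p=0$ on $\R^{1+n}$. Let $(d,p)$ be $(9,3)$, $(7,5)$ or $(6,7)$, and let $n\ge d$. We show that every nonempty compact subset of an $(n-d)$-dimensional submanifold of $\R^n$ is exactly the blow-up set of a solution with $C_c^\infty$ data. Thus a defocusing wave can break down simultaneously on a sphere, or on a Cantor set, and every Hausdorff dimension in $[0,n-d]$ occurs.

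This is a consequence of a local theorem, valid on any Lorentzian manifold and with arbitrary polynomial lower-order terms, which places a singularity along any spacelike submanifold of codimension $d+1$. The transversal profile is the discretely self-similar solution of Cadiot, Ionescu and Palasek. We also prove that their solution is stable, without symmetry assumptions, on an analytic manifold of data of finite codimension. The proofs rest on right inverses for the linearized operator at almost every order of vanishing, and use no numerical information about its spectrum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem}
This paper concerns the equation
\begin{equation}\label{eq:nlw}
\partial_t^2u-\Delta u+u^p=0,\qquad u:I\times\R^n\to\R,
\end{equation}
with $p\ge3$ odd. Throughout, $\alpha:=\frac2{p-1}\in(0,1]$. The conserved energy is positive, but when $n>2+2\alpha$ it is too weak to control the solution at small scales.

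It is now known that smooth solutions can break down in this regime. Tao \cite{Ta} proved this for systems with a suitably chosen potential. Following the work of Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS} on the Schr\"odinger equation, Shao--Wei--Zhang \cite{SWZ1} and Buckmaster--Chen \cite{BC} treated complex-valued waves. For real-valued waves, Cadiot--Ionescu--Palasek \cite{CIP} gave a computer-assisted construction of radial, discretely self-similar (DSS) solutions in dimension $d$ when
\begin{equation}\label{eq:cases}
(d,p)\in\{(9,3),\ (7,5),\ (6,7)\}.
\end{equation}
Shao--Wei--Zhang \cite{SWZ2} then obtained real-valued blow-up in all dimensions $n\ge4$ for large $p$.

These results on \eqref{eq:nlw} exhibit particular radial solutions that are singular at the vertex of a cone. Higher dimensions are reached by adding variables and truncating the data. The truncated solution is known to blow up, but the time and place of its first singularity are not identified. This leaves three basic questions. What can the singular set look like? Does blow-up survive when the scaling and rotation symmetries of the equation are destroyed? Is it stable under perturbations of the data? The last question is raised in \cite[Remark 1.2]{CIP}.

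For \emph{focusing} equations such questions have a long history. Singularities modeled on the ODE $u''=u^p$ can be placed on spacelike hypersurfaces, and hence on arbitrary compact sets; see Kichenassamy--Littman \cite{KL}, Killip--Visan \cite{KV}, Cazenave--Martel--Zhao \cite{CMZ1,CMZ2} and Kadar--Li \cite{KaLi}. The defocusing ODE has only bounded solutions, so this model is not available for \eqref{eq:nlw}. Singularities with a lower-dimensional transversal profile were constructed on spheres for the focusing Schr\"odinger equation in \cite{RS}, and focusing blow-up on curved backgrounds was studied in \cite{NS}. For the stability of self-similar waves see the survey \cite{Do}, and \cite{Ki} for a finite-codimension result. Discretely self-similar blow-up for an equation of wave maps type is analyzed in \cite{GHW}, and the region outside the light cone of an isolated singularity in \cite{KaKe}.

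\subsection{The main theorems}
Fix a pair $(d,p)$ in \eqref{eq:cases}. The \emph{blow-up set} of a solution on $[0,T)\times\R^n$ is the set of $X\in\R^n$ such that $u$ is unbounded in every neighborhood of $(T,X)$. Submanifolds are smooth and embedded.

\begin{theorem}\label{thm:set}
Let $n\ge d$, and let $E$ be a nonempty compact subset of an $(n-d)$-dimensional submanifold of $\R^n$. There are $T>0$ and real data in $C_c^\infty(\R^n)\times C_c^\infty(\R^n)$ for which the solution $u$ of \eqref{eq:nlw} is smooth on
\[
([0,T]\times\R^n)\setminus(\{T\}\times E)
\]
and has blow-up set $E$. More precisely, for every $X_0\in E$ and all $t<T$ close to $T$,
\begin{equation}\label{eq:rate}
\tfrac12(T-t)^{-\alpha}\le\sup_{|X-X_0|\le2(T-t)}|u(t,X)|\le\|u(t)\|_{L^\infty(\R^n)}\le C(T-t)^{-\alpha}.
\end{equation}
\end{theorem}

To state the underlying local result we need the profile. Write $z=(s,x)\in[0,\infty)\times\R^d$ and $R:=|z|$, where $s$ is the time remaining before blow-up. In Section~\ref{sec:profile} we extend the solution of \cite{CIP} to a DSS solution $U(z)$, radial in $x$ and smooth on the closed half-space minus the origin.

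Let $(\mathcal M,g)$ be a smooth, time-oriented Lorentzian manifold of dimension $1+n$, with $n\ge d$. Let $S\subset\mathcal M$ be a spacelike hypersurface, and let $\Sigma\subset S$ be a submanifold of dimension $n-d$. Near a compact part of $\Sigma$ we use \emph{normal coordinates} $(s,x,y)$. Here $y\in\Sigma$, and $x$ belongs to the $d$-dimensional normal space of $\Sigma$ in $S$ at $y$. The point $(s,x,y)$ is reached from $\exp^S_y(x)\in S$ by following the past-directed normal geodesic for proper time $s$. We consider the equation
\begin{equation}\label{eq:gen}
Pu+\sum_{q=0}^pa_qu^q=0,\qquad P:=-\Box_g+Z,
\end{equation}
where $Z$ is a smooth real vector field, $a_q\in C^\infty(\mathcal M;\R)$, and $a_p>0$ on $\Sigma$. The sign convention is such that $-\Box_g=\partial_t^2-\Delta$ on Minkowski space.

\begin{theorem}\label{thm:local}
For every compact set $K\subset\Sigma$ there are a neighborhood $\mathcal O$ of $K$ in $\mathcal M$ and a real solution $u$ of \eqref{eq:gen}, smooth on $(\mathcal O\cap\{s\ge0\})\setminus\Sigma$, such that for all multi-indices $\gamma,\beta$
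\begin{equation}\label{eq:asym}
\Big|\partial_z^\gamma\partial_y^\beta\Big(u(z,y)-a_p(y)^{-\frac1{p-1}}U(z)\Big)\Big|\le C_{\gamma,\beta}R^{-\frac\alpha2-|\gamma|}.
\end{equation}
The derivatives are taken in local orthonormal trivializations of the normal bundle.
\end{theorem}

Since $U$ has size $R^{-\alpha}$, the solution is singular at every point of $\Sigma\cap\mathcal O$. Our third result concerns perturbations of the data. Let $\HH^m:=H^m\times H^{m-1}$. When $n>d$ we regard $U$ as a function on $[0,\infty)\times\R^n$ that does not depend on the last $n-d$ variables.

\begin{theorem}\label{thm:stab}
Let $n\ge d$, and let $m>\frac n2+1$ be an integer. There are $\eta>0$, data $\mathbf u^\flat\in C_c^\infty(\R^n)^2$, and a real-analytic submanifold $\mathcal W\subset\HH^m(\R^n)$ of finite codimension through $\mathbf u^\flat$, with the following properties.

(i) If $\mathbf u\in\mathcal W$, then the solution $u$ of \eqref{eq:nlw} with data $\mathbf u$ has lifespan at most $1$. It is defined in the whole cone $\{0\le t<1,\ |X|\le1-t\}$, and there
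\[
|u(t,X)-U(1-t,X)|\le C\|\mathbf u-\mathbf u^\flat\|_{\HH^m}(1-t)^{-\alpha+\eta}.
\]

(ii) If $n=d$, then the lifespan equals $1$ and the blow-up set is $\{0\}$.

(iii) Every dense linear subspace of $\HH^m(\R^n)$ meets $\mathcal W$. In particular, some real Schwartz data with compactly supported Fourier transform blow up in finite time.
\end{theorem}

\begin{remark}\label{rem:intro}
We comment on the scope of these statements.
\begin{enumerate}[(i)]
\item \emph{The size of the singular set.} Theorem~\ref{thm:set} gives blow-up sets of every Hausdorff dimension in $[0,n-d]$. Conversely, for a solution satisfying the upper bound in \eqref{eq:rate} the dimension is at most $n-2-2\alpha$ (Proposition~\ref{prop:upper}). For $p=7$, the largest dimension of such a set therefore lies between $n-6$ and $n-\frac83$, for every $n\ge6$.

\item \emph{Other equations.} Theorem~\ref{thm:local} covers Klein--Gordon equations, double-well potentials and damped waves, on arbitrary smooth backgrounds.

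\item \emph{The computer-assisted input.} The only computer-assisted fact we use is the existence theorem of \cite{CIP}, quoted as Proposition~\ref{prop:CIP}.

\item \emph{What is not proved.} We do not enlarge the set of pairs $(n,p)$ for which blow-up of \eqref{eq:nlw} is known. In particular, we do not settle the question of blow-up in the whole supercritical range. We also do not compute the codimension of $\mathcal W$, so we do not decide whether an open set of data blows up.
\end{enumerate}
\end{remark}

\subsection{Strategy of the proof and the main ideas}

\subsubsection{The linear analysis} The operator $L:=\partial_s^2-\Delta_x+pU^{p-1}$ is invariant, up to a factor, under one dilation $z\mapsto\lambda z$. Solving $Lw=0$ over one period and rescaling defines a bounded operator $M$ on Cauchy data. At the top order of regularity the potential does not contribute to the energy inequality, while the rescaling gains a factor $\lambda^{m-d/2}$. Hence the essential spectral radius of $M$ on $\HH^m$ tends to zero as $m\to\infty$.

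As a consequence, for a dense set of $\mu\in\R$, we can solve $Lw=F$ with $w=O(R^\mu)$ whenever $F=O(R^{\mu-2})$, with corresponding bounds on all derivatives. We work in a domain that is strictly larger than the light cone and contains a neighborhood of the origin in the half-space. This is what allows us to identify singular sets exactly.

\subsubsection{Singularities along a submanifold} In normal coordinates, the curvature of $g$, the bending of $\Sigma$, the derivatives along $\Sigma$, and the lower powers of $u$ are all of lower order with respect to scaling in $z$. They cannot be treated by a contraction argument, because they lose derivatives. We remove them one order at a time, using the right inverses of $L$ with $y$ as a parameter, and sum the corrections by Borel's method. The remaining error vanishes to infinite order and is removed by solving backwards in time from $S$.

The combination of a high-order ansatz with a backward correction is classical; see \cite{KST,CMZ1,SWZ1}. The step that differs here is the construction of the ansatz. Each correction solves a wave equation with a large, non-explicit, log-periodic potential, in place of an ODE. To pass to Theorem~\ref{thm:set} we use a device from \cite{KV}: we bend $\Sigma$ towards the future away from $E$.

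\subsection{Organization}
Section~\ref{sec:profile} extends the profile to a half-space, and Section~\ref{sec:linear} contains the linear theory. Theorems~\ref{thm:local} and~\ref{thm:set} are proved in Section~\ref{sec:sub}, and Theorem~\ref{thm:stab} in Section~\ref{sec:stab}. Appendix~\ref{app} proves the upper bound mentioned in Remark~\ref{rem:intro}.

We freely use the standard local theory of \eqref{eq:nlw} \cite{So}: energy inequalities in truncated cones, finite speed of propagation, local well-posedness in $\HH^m$ for $m>\frac n2+1$, and persistence of regularity while the solution remains bounded. We write $w[s]:=(w,\partial_sw)(s,\cdot)$, and $B_r$ for the ball of radius $r$ centered at the origin.

\section{The profile on a half-space}\label{sec:profile}

The next statement is contained in \cite[Theorem 1.1 and Proposition 2.4]{CIP}, written in the variable $s=T-t$.

\begin{proposition}[Cadiot--Ionescu--Palasek]\label{prop:CIP}
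Let $(d,p)$ be as in \eqref{eq:cases} and let $\rho_*:=1.0011$. There are $\omega>0$ and a real-analytic function $W:\R\times(-\rho_*,\rho_*)\to\R$, $2\pi$-periodic in the first variable and even in the second, such that
\[
u^*(s,x):=s^{-\alpha}W(-\omega\log s,|x|/s)
\]
solves $\partial_s^2u-\Delta u+u^p=0$ on $\{|x|<\rho_*s\}\subset\R^{1+d}$. Moreover $\max_{|x|\le s}|u^*(s,x)|\ge s^{-\alpha}$ for all $s>0$.
\end{proposition}

Set $\lambda:=e^{-2\pi/\omega}\in(0,1)$, so that $u^*(\lambda z)=\lambda^{-\alpha}u^*(z)$. The following argument is taken from the proof of \cite[Theorem 1.1(ii)]{CIP}.

\begin{lemma}\label{lem:radial}
Prescribe at $s=1$ radial data in $C_c^\infty(\R^d)^2$ that agree with $u^*[1]$ on $B_1$. Then the corresponding solution is smooth on $([0,1]\times\R^d)\setminus\{0\}$.
\end{lemma}

\begin{proof}
While it exists, the solution equals $u^*$ on $\{|x|\le s\}$. Energy conservation and the radial Sobolev inequality give $|u|\le C|x|^{1-d/2}$. These two facts bound $u$ on $\{s\ge\delta\}$ for each $\delta>0$, so $u$ exists and is smooth for $0<s\le1$. Let $x_0\neq0$ and $s_0:=\min\{1,|x_0|/4\}$. The solution is bounded on $\{0<s\le s_0,\ |x-x_0|\le s_0+s\}$. Local energy estimates then bound all its derivatives there, so $u$ extends smoothly to $s=0$ near $x_0$.
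\end{proof}

\begin{proposition}\label{prop:U}
There is a real solution $U$ of $\partial_s^2U-\Delta U+U^p=0$, smooth on $([0,\infty)\times\R^d)\setminus\{0\}$ and radial in $x$, that equals $u^*$ on $\{|x|\le s\}$ and satisfies
\begin{equation}\label{eq:U}
U(\lambda z)=\lambda^{-\alpha}U(z),\qquad|\partial^\gamma U|\le C_\gamma R^{-\alpha-|\gamma|},\qquad\max_{|x|\le s}|U(s,x)|\ge s^{-\alpha}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\eps:=10^{-3}$, so that $1+\eps<\rho_*$. Apply Lemma~\ref{lem:radial} to data that agree with $u^*[1]$ on $B_{1+\eps}$, and call the solution $u$. By finite speed of propagation, $u=u^*$ on $\{0<s\le1,\ |x|\le(1+\eps)s\}$. The solution $\lambda^\alpha u(\lambda z)$ also equals $u^*$ on this set, so it has the same data as $u$ on $\{1\}\times B_{1+\eps}$. Therefore
\[
u(z)=\lambda^\alpha u(\lambda z)\qquad\text{for }0\le s\le1,\quad|x|\le\eps+s,\quad z\ne0.
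\]
This region is a punctured neighborhood of the origin in the half-space, and $z\mapsto\lambda z$ maps it into itself. For each $z\ne0$ the number $\lambda^{j\alpha}u(\lambda^jz)$ is thus independent of $j$ for large $j$, and we call it $U(z)$. The derivative bounds follow from the scaling identity and smoothness on $\{\lambda\le R\le1\}$.
\end{proof}

\section{The linearized equation}\label{sec:linear}

\subsection{Setting}
We treat two situations together:
\begin{equation}\label{eq:two}
\text{(a)}\ \ n=d,\ \kappa=1;\qquad\qquad\text{(b)}\ \ n>d,\ \kappa=0.
\end{equation}
Case (b) is needed only for Theorem~\ref{thm:stab}. In this section $z=(s,x)\in\R^{1+n}$. We set
\[
D:=\{0\le s\le1,\ |x|\le\kappa+s\}\setminus\{0\},\qquad D':=D\cap\{s+|x|\ge\lambda\},\qquad B:=B_{1+\kappa}.
\]
Then $D'$ is a compact Lipschitz domain that contains $\{\lambda\}\times\lambda B$, and $D=\bigcup_{j\ge0}\lambda^jD'$. In both cases $V:=pU^{p-1}$ is smooth on $D$, and $V(\lambda z)=\lambda^{-2}V(z)$. Let
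\[
L:=\partial_s^2-\Delta_x+V.
\]

For a function $w$ on $D$ put $w_j(z):=w(\lambda^jz)$, and define
\[
\|w\|_{X^{m,\mu}}:=\sup_{j\ge0}\lambda^{-j\mu}\|w_j\|_{H^m(D')},\qquad S^\mu:=\bigcap_mX^{m,\mu}.
\]
By Sobolev embedding, $S^\mu$ is the Fr\'echet space of smooth functions on $D$ satisfying $|\partial^\gamma w|\le C_\gamma R^{\mu-|\gamma|}$ for all $\gamma$. For Cauchy data $f=(f^0,f^1)$ on $B$ we write $\|f\|_m$ for the norm of $\HH^m(B)$, and
\[
[f]_m^2:=\sum_{|\gamma|=m-1}\int_B|\nabla\partial^\gamma f^0|^2+|\partial^\gamma f^1|^2\,dx.
\]
For $m\ge2$ we have $\|f\|_m\simeq[f]_m+\|f\|_{m-1}$.

Let $0<\delta<1$. If a point $(s,x)$ lies in $D\cap\{s+|x|\ge\delta\}$, then so does its past cone $\{(s',x'):s\le s'\le1,\ |x'-x|\le s'-s\}$. On such a set we can therefore solve the Cauchy problem from $s=1$ by extending the potential, the source and the data to the whole slab, and the result does not depend on the extensions. In particular, for $m\ge1$, the problem $Lw=F$, $w[1]=f$ has a unique solution on $D'$, and
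\begin{equation}\label{eq:basic}
\|w\|_{H^m(D')}+\|w_1[1]\|_m\le C_m\big(\|f\|_m+\|F\|_{H^{m-1}(D')}\big).
\end{equation}
Here the higher $s$-derivatives are recovered from the equation. We write
\[
w_1[1]=Mf+NF,
\]
which defines the \emph{period map} $M:\HH^m(B)\to\HH^m(B)$ and a bounded operator $N:H^{m-1}(D')\to\HH^m(B)$.

Letting $\delta\to0$, we can solve the Cauchy problem on all of $D$ when $F\in X^{m-1,\mu-2}$. By the scaling of $V$ we have $Lw_j=\lambda^{2j}F_j$. Hence the data $f_j:=w_j[1]$ satisfy
\begin{equation}\label{eq:rec}
f_{j+1}=Mf_j+g_j,\qquad g_j:=N(\lambda^{2j}F_j),\qquad\|g_j\|_m\le C\lambda^{j\mu}\|F\|_{X^{m-1,\mu-2}}.
\end{equation}

\subsection{The spectrum of the period map}

\begin{lemma}\label{lem:LY}
For $m\ge2$,
\begin{equation}\label{eq:LY}
[Mf]_m\le\lambda^{m-n/2}[f]_m+C_m\|f\|_{m-1}.
\end{equation}
For every $\mu<m-\frac n2$, the spectrum of $M$ on (the complexification of) $\HH^m(B)$ in $\{|\zeta|\ge\lambda^\mu\}$ consists of finitely many eigenvalues of finite algebraic multiplicity.
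\end{lemma}

\begin{proof}
Let $Lw=0$ and $w[1]=f$. Apply the energy inequality for $\partial_s^2-\Delta$ to the vector $(\partial_x^\gamma w)_{|\gamma|=m-1}$ on $\{\lambda\le s\le1,\ |x|\le\kappa+s\}$. The square root of its energy on $\{\lambda\}\times B_{\kappa+\lambda}$ is at most
\[
[f]_m+C\int_\lambda^1\|Vw(s)\|_{H^{m-1}(B_{\kappa+s})}\,ds\le[f]_m+C\|f\|_{m-1}.
\]
In the last step we used the energy estimate at level $m-1$. Since $\lambda B\subset B_{\kappa+\lambda}$, rescaling gives \eqref{eq:LY}.

The operator $M$ is bounded on $\HH^{m-1}(B)$, so iterating \eqref{eq:LY} gives
\[
\|M^jf\|_m\le C\lambda^{j(m-n/2)}\|f\|_m+C_j\|f\|_{m-1},
\]
with $C$ independent of $j$. The embedding $\HH^m(B)\subset\HH^{m-1}(B)$ is compact. Hennion's theorem \cite{He} states that such inequalities, together with the compact embedding, bound the essential spectral radius of $M$ by $\lambda^{m-n/2}$. This is the second assertion.
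\end{proof}

We call $(m,\mu)$ \emph{admissible} if $m\ge2$, $\mu<m-\frac n2$, and $M$ has no eigenvalue of modulus $\lambda^\mu$ on $\HH^m(B)$. We call $\mu$ admissible if this holds for some $m$. By Lemma~\ref{lem:LY}, the admissible $\mu$ are dense in $\R$.

Fix an admissible pair. Let $\Pi$ be the spectral projection of $M$ associated with $\{|\zeta|>\lambda^\mu\}$. It has finite rank and preserves real data. Put $\HH_+:=\operatorname{ran}\Pi$ and $\HH_-:=\ker\Pi$. There are $\theta_-<\lambda^\mu<\theta_+$ such that
\begin{equation}\label{eq:dich}
\|M^j(I-\Pi)\|\le C\theta_-^j,\qquad\|M^{-j}\Pi\|\le C\theta_+^{-j}\qquad(j\ge0),
\end{equation}
where $M^{-1}$ denotes the inverse of $M$ on $\HH_+$.

\begin{lemma}\label{lem:smooth}
$\HH_+\subset C^\infty(\overline B)^2$.
\end{lemma}

\begin{proof}
Let $m'>m$. By Lemma~\ref{lem:LY}, a spectral value of $M$ on $\HH^{m'}(B)$ of modulus $\lambda^\mu$ would be an eigenvalue, and hence also an eigenvalue on $\HH^m(B)$. The circle $|\zeta|=\lambda^\mu$ therefore lies in both resolvent sets, and on it the two resolvents agree on $\HH^{m'}(B)$. Integrating over the circle shows that $\Pi$ preserves $\HH^{m'}(B)$. This space is dense in $\HH^m(B)$ and $\HH_+$ is finite-dimensional, so $\HH_+=\Pi\HH^{m'}(B)\subset\HH^{m'}(B)$.
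\end{proof}

\subsection{Right inverses}

\begin{proposition}\label{prop:inverse}
Let $(m,\mu)$ be admissible. For $f\in\HH_-$ and $F\in X^{m-1,\mu-2}$ there is a unique $f^+\in\HH_+$ such that the solution of $Lw=F$, $w[1]=f+f^+$, belongs to $X^{m,\mu}$. Write this solution as $w=Hf+G_\mu F$. Then:
\begin{enumerate}[(i)]
\item $\|w\|_{X^{m,\mu}}\le C\big(\|f\|_m+\|F\|_{X^{m-1,\mu-2}}\big)$. Moreover $f^+=\Gamma F$, where $\Gamma:X^{m-1,\mu-2}\to\HH_+$ is linear and bounded.
\item $G_\mu$ maps $S^{\mu-2}$ continuously into $S^\mu$.
\item In case (a) of \eqref{eq:two}, $G_\mu$ commutes with the action of $O(d)$ on $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
With $g_j$ as in \eqref{eq:rec}, define
\[
f_j:=M^jf+\sum_{0\le i<j}M^{j-1-i}(I-\Pi)g_i-\sum_{i\ge j}M^{j-1-i}\Pi g_i.
\]
By \eqref{eq:dich} the series converges, and
\begin{equation}\label{eq:fj}
\|f_j\|_m\le C\lambda^{j\mu}\big(\|f\|_m+\|F\|_{X^{m-1,\mu-2}}\big).
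\end{equation}
The sequence satisfies \eqref{eq:rec}, and $f_0=f+\Gamma F$ with $\Gamma F:=-\sum_{i\ge0}M^{-1-i}\Pi g_i$. The solution $w$ with $w[1]=f_0$ therefore has $w_j[1]=f_j$ for all $j$. Applying \eqref{eq:basic} to each $w_j$ gives (i).

For uniqueness, suppose that $Lw=0$, $w\in X^{m,\mu}$ and $w[1]\in\HH_+$. The trace theorem gives $\|M^jw[1]\|_{m-1}\le C\lambda^{j\mu}$. All norms on $\HH_+$ are equivalent, so \eqref{eq:dich} forces $w[1]=0$.

For (ii), let $f=0$ and $F\in S^{\mu-2}$. By Lemma~\ref{lem:smooth}, $f_0$ is smooth, and each of its Sobolev norms is at most a constant times $\|F\|_{X^{m-1,\mu-2}}$. Hence all the $f_j$ are smooth. Suppose that \eqref{eq:fj} holds with $m'-1\ge m$ in place of $m$. Then \eqref{eq:LY} and \eqref{eq:rec} give
\[
[f_{j+1}]_{m'}\le\lambda^{m'-n/2}[f_j]_{m'}+C\lambda^{j\mu}\|F\|_{X^{m'-1,\mu-2}}.
\]
Since $\lambda^{m'-n/2}<\lambda^\mu$, this yields \eqref{eq:fj} with $m'$ in place of $m$. Induction and \eqref{eq:basic} prove (ii).

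Finally, in case (a) the potential and the domain are rotation invariant. Thus $M$ and $\Pi$ commute with $O(d)$, and (iii) follows from uniqueness.
\end{proof}

\section{Singularities along submanifolds}\label{sec:sub}

In this section $x$ is again $d$-dimensional, and we use case (a) of \eqref{eq:two} in the variable $z=(s,x)$.

\subsection{The equation in normal coordinates}
Fix a relatively compact open subset $\Sigma_0$ of $\Sigma$ containing $K$. For small $\eps_0>0$, normal coordinates are valid for $y\in\Sigma_0$ and $R<2\eps_0$. In them $g=-ds^2+h_s$, where $h_s$ is a Riemannian metric, and so
\[
P=\partial_s^2-\Delta_{h_s}+(\text{first-order terms}).
\]
On $\Sigma$ the vectors $\partial_{x_i}$ are orthonormal and orthogonal to the vectors $\partial_{y_l}$. Hence
\begin{equation}\label{eq:Q}
P=\partial_s^2-\Delta_x+Q,
\end{equation}
where $Q$ is a sum of operators $\partial_{x_i}\partial_{x_j}$ with smooth coefficients vanishing on $\Sigma$, operators $\partial_{x_i}\partial_{y_l}$ and $\partial_{y_l}\partial_{y_{l'}}$ with smooth coefficients, and a smooth vector field. The fiber Laplacian $\Delta_x$ does not depend on the orthonormal trivialization, so neither does $Q$.

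Consider the bundle over $\Sigma_0$ with fiber $D$ associated with the normal bundle. Let $\Sy^\mu$ be the space of smooth functions on it such that
\[
|\partial_z^\gamma\partial_y^\beta w|\le C_{\gamma,\beta}R^{\mu-|\gamma|}\qquad\text{for all }\gamma,\beta,\text{ locally uniformly in }y.
\]
A change of trivialization adds rotation fields in $x$ to $\partial_y$, so $\Sy^\mu$ is well defined. We have $\Sy^\mu\cdot\Sy^{\mu'}\subset\Sy^{\mu+\mu'}$. Functions that are smooth up to $z=0$ belong to $\Sy^0$, and to $\Sy^1$ if they vanish there.

In a trivialization, an element of $\Sy^\mu$ is a smooth function of $y$ with values in $S^\mu$. By Proposition~\ref{prop:inverse}(ii) and (iii), for admissible $\mu$ we can apply $G_\mu$ in each fiber. This gives
\begin{equation}\label{eq:G}
G_\mu:\Sy^{\mu-2}\to\Sy^\mu,\qquad LG_\mu=I.
\end{equation}

Fix $\chi\in C_c^\infty([0,2))$ equal to $1$ on $[0,1]$, and let $a(y):=a_p(0,y)$. Define
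\begin{align*}
\Er(u)&:=\partial_s^2u-\Delta_xu+au^p+\mathcal R(u),\\
\mathcal R(u)&:=\chi(R/\eps_0)\Big(Qu+(a_p-a)u^p+\sum_{q<p}a_qu^q\Big).
\end{align*}
For $R\le\eps_0$, the equation $\Er(u)=0$ is \eqref{eq:gen}. The operator $\chi(R/\eps_0)Q$ maps $\Sy^\mu$ to $\Sy^{\mu-1}$. Using $(p-1)\alpha=2$ and $\alpha\le1$, we find that for $u\in\Sy^{-\alpha}$ and $w\in\Sy^\mu$ with $\mu\ge-\alpha$,
\begin{equation}\label{eq:R}
\mathcal R(u)\in\Sy^{-2},\qquad\mathcal R(u+w)-\mathcal R(u)\in\Sy^{\mu-2+\alpha},\qquad\Er(u+w)-\Er(u)\in\Sy^{\mu-2}.
\end{equation}
The leading term of our solution is
\[
u^{(0)}(z,y):=a(y)^{-\frac1{p-1}}U(z)\in\Sy^{-\alpha}.
\]
It satisfies $\Er(u^{(0)})=\mathcal R(u^{(0)})\in\Sy^{-2}$ and $pa(u^{(0)})^{p-1}=V$.

\subsection{The approximate solution}

\begin{lemma}\label{lem:formal}
There is $\hat u\in u^{(0)}+\Sy^{-\alpha/2}$ such that $\Er(\hat u)\in\Sy^\mu$ for every $\mu$.
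\end{lemma}

\begin{proof}
Choose admissible numbers $\mu_j$ with
\[
-\tfrac\alpha2<\mu_1<0,\qquad\tfrac\alpha4\le\mu_{j+1}-\mu_j\le\tfrac\alpha2.
\]
We construct $u^{(j)}=u^{(j-1)}+w^{(j)}$ so that $w^{(j)}\in\Sy^{\mu_j}$ and
\begin{equation}\label{eq:ind}
\Er(u^{(j)})\in\Sy^{\mu_{j+1}-2}.
\end{equation}
For $j=0$, \eqref{eq:ind} holds because $\mu_1<0$. Given $u=u^{(j-1)}$, set $w=w^{(j)}:=-G_{\mu_j}\Er(u)\in\Sy^{\mu_j}$. By \eqref{eq:G},
\[
\Er(u+w)=a\big[(u+w)^p-u^p-p(u^{(0)})^{p-1}w\big]+\mathcal R(u+w)-\mathcal R(u).
\]
The bracket is $w$ times a homogeneous polynomial of degree $p-1$ in $u^{(0)}$, $u-u^{(0)}$ and $w$. Each monomial of this polynomial contains a factor $u-u^{(0)}$ or $w$, and both lie in $\Sy^{-\alpha/2}$. The bracket therefore has order
\[
\mu_j-\tfrac\alpha2-(p-2)\alpha=\mu_j-2+\tfrac\alpha2\ge\mu_{j+1}-2.
\]
Together with \eqref{eq:R}, this proves \eqref{eq:ind}.

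We now sum the corrections. As $\eps\to0$, the function $\chi(R/\eps)w^{(j)}$ tends to zero in $\Sy^{\mu_i}$ for each $i<j$. Enumerate the seminorms of each of these Fr\'echet spaces. Choose $\eps_j>0$ so small that, for all $i<j$, the first $j$ seminorms of $\chi(R/\eps_j)w^{(j)}$ in $\Sy^{\mu_i}$ are at most $2^{-j}$. Then
\[
\hat u:=u^{(0)}+\sum_{j\ge1}\chi(R/\eps_j)w^{(j)}
\]
satisfies $\hat u-u^{(j)}\in\Sy^{\mu_{j+1}}$ for every $j\ge0$. By \eqref{eq:R} and \eqref{eq:ind}, $\Er(\hat u)\in\Sy^{\mu_{j+1}-2}$ for every $j$.
\end{proof}

From now on we work on $[0,s_1]\times S_0$, where $S_0:=\{|x|<\eps_0/2,\ y\in\Sigma_0\}\subset S$ and $s_1\le\eps_0/2$. There $\Er(u)$ is the left-hand side of \eqref{eq:gen}. We call a smooth function \emph{flat} on a set if all its derivatives vanish there. By Lemma~\ref{lem:formal}, $\Er(\hat u)$ extends smoothly to $\Sigma_0$ and is flat on it. We next make the error flat on all of $\{s=0\}$.

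\begin{lemma}\label{lem:flat}
There is $w\in C^\infty([0,s_1]\times S_0)$, flat on $\Sigma_0$, such that $e:=\Er(\hat u+w)$ is smooth on $[0,s_1]\times S_0$ and flat on $\{s=0\}$.
\end{lemma}

\begin{proof}
We can write
\begin{equation}\label{eq:taylor}
\Er(\hat u+w)=\Er(\hat u)+Pw+\sum_{q=1}^pc_qw^q,
\end{equation}
where every derivative of $c_q$ is bounded by a power of $1/R$, locally uniformly in $y$. The operator $P-\partial_s^2$ contains at most one $s$-derivative.

Put $\varphi_0=\varphi_1=0$. Requiring that $\partial_s^j$ of \eqref{eq:taylor} vanish on $S_0\setminus\Sigma_0$ determines $\varphi_{j+2}=\partial_s^{j+2}w|_{s=0}$ from $\varphi_0,\dots,\varphi_{j+1}$. Every term in this formula contains a derivative of $\Er(\hat u)$ or of an earlier $\varphi_i$. By induction, each $\varphi_j$ extends to a smooth function on $S_0$ that is flat on $\Sigma_0$.

Borel's theorem gives a smooth $w$ with $\partial_s^jw|_{s=0}=\varphi_j$ for all $j$. This $w$ is flat on $\Sigma_0$, so \eqref{eq:taylor} is smooth up to $\Sigma_0$. It is flat on $S_0\setminus\Sigma_0$ by construction, and hence on $S_0$ by continuity.
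\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}
Let $\tilde u:=\hat u+w$, and fix $\phi\in C_c^\infty(S_0)$ equal to $1$ near $K$. It suffices to find, for some $s_0>0$, a smooth function $v$ on $[0,s_0]\times S_0$ that is flat on $\{s=0\}$ and solves
\begin{equation}\label{eq:v}
Pv=-\phi e-\sum_{q=1}^pa_q\big[(\phi\tilde u+v)^q-(\phi\tilde u)^q\big]=:-\phi e-\sum_{q=1}^pb_qv^q.
\end{equation}
Indeed, $u:=\tilde u+v$ then solves \eqref{eq:gen} where $\phi=1$. It satisfies \eqref{eq:asym} because $w$ and $v$ are flat on $\Sigma_0$.

The coefficients $b_q$ are polynomials of degree at most $p-1$ in $\phi\tilde u$. Since $R\ge s$,
\begin{equation}\label{eq:b}
|\partial^\gamma b_q|\le C_\gamma s^{-2-|\gamma|}.
\end{equation}
We consider functions whose support at time $s$ lies within distance $C_0s$ of $\operatorname{supp}\phi$, where $C_0$ exceeds the speed of propagation of $P$. After decreasing $s_1$, these supports stay in a fixed compact subset of $S_0$. Let $P^{-1}F$ denote the solution of $Pv=F$ with $v[0]=0$. This operator preserves the support condition. The energy inequality gives $\|\partial_sv(s)\|_{H^i}\le C_i\int_0^s\|F\|_{H^i}$, and hence
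\begin{equation}\label{eq:Pinv}
\|P^{-1}F(s)\|_{H^i}\le C_i\int_0^s(s-s')\|F(s')\|_{H^i}\,ds'\qquad(i\ge0).
\end{equation}

Fix an integer $m>\frac n2+1$. For $0<s_0\le\min\{s_1,1\}$ and $\nu\ge2m+2$, define on continuous $H^m$-valued functions the norm
\[
|v|_{m,\nu}:=\sup_{0<s\le s_0}\ \max_{0\le i\le m}s^{i-\nu}\|v(s)\|_{H^i},
\]
and define $|F|_{m,\nu-2}$ by the same formula. In the next three estimates, $C$ depends on $m$ but not on $\nu$ or $s_0$. From \eqref{eq:Pinv} and \eqref{eq:b},
\[
|P^{-1}F|_{m,\nu}\le\frac{C}{(\nu-m-1)^2}|F|_{m,\nu-2},\qquad|b_qv|_{m,\nu-2}\le C|v|_{m,\nu}.
\]
Let $v$ and $v'$ lie in the unit ball, and let $2\le q\le p$. The algebra property of $H^m$ gives
\[
\|v(s)^q-v'(s)^q\|_{H^m}\le Cs^{q(\nu-m)}|v-v'|_{m,\nu}\le Cs^\nu|v-v'|_{m,\nu}.
\]
Consequently the map
\[
v\longmapsto-P^{-1}\Big(\phi e+\sum_{q=1}^pb_qv^q\Big)
\]
has Lipschitz constant at most $C(\nu-m-1)^{-2}$ on the unit ball. We first choose $\nu$ so that this is at most $\frac12$. Since $e$ is flat on $\{s=0\}$, we can then choose $s_0$ so that the image of $0$ has norm at most $\frac12$. The contraction principle gives a unique solution $v$ of \eqref{eq:v} in the unit ball.

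To prove regularity, repeat the argument with any $m'\ge m$ and any sufficiently large $\nu'\ge\nu$. This gives a solution on a possibly shorter interval $(0,s_0']$. Since $|\cdot|_{m,\nu}\le|\cdot|_{m',\nu'}$, it coincides with $v$ there. On $[s_0',s_0]$ the coefficients are smooth and $v$ is bounded, so higher regularity persists. Hence $v$ is smooth in the spatial variables, and its spatial derivatives are $O(s^\infty)$. The same holds for $\partial_sv$ by the energy inequality, and for higher $s$-derivatives by the equation. Thus $v$ is smooth and flat on $\{s=0\}$. \qed

\subsection{Proof of Theorem~\ref{thm:set}}
Let $Y\subset\R^n$ be an $(n-d)$-dimensional submanifold containing $E$. Choose a smooth function $h\ge0$ on $\R^n$ with zero set exactly $E$ and with $|\nabla h|\le\frac12$. For instance, take a sum, with rapidly decreasing coefficients, of nonnegative bump functions whose positivity sets cover $\R^n\setminus E$ and avoid $E$. In Minkowski space let
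\[
S:=\{t=h(X)\},\qquad\Sigma:=\{(h(X),X):X\in Y\},\qquad K:=\{0\}\times E.
\]
The hypersurface $S$ is spacelike, the half-space $\{t\le0\}$ lies on its past side, and $\Sigma\cap\{t\le0\}=K$. Write $E_r:=\{\dist(\cdot,E)\le r\}$. Theorem~\ref{thm:local} gives $\delta>0$ and a solution $u^{\rm in}$ of \eqref{eq:nlw} that is smooth on $([-\delta,0]\times E_{4\delta})\setminus K$.

\emph{Localization.} Choose smooth functions $\chi_1,\chi_2$ on $\R^n$ such that $\chi_1=1$ on $E_{3\delta}$, $\chi_1$ is supported in the interior of $E_{4\delta}$, $\chi_2=0$ on $E_{\delta/2}$, and $\chi_2=1$ outside $E_\delta$. The data
\[
\chi_1\chi_2\,(u^{\rm in},\partial_tu^{\rm in})(-T),\qquad0\le T\le\delta,
\]
form a bounded set in each $\HH^m(\R^n)$. The corresponding smooth solutions $u^{\rm out}$ therefore exist for a time $T_0>0$ independent of $T$.

Fix $0<T<\min\{T_0,\delta/2\}$. By finite speed of propagation, $u^{\rm in}=u^{\rm out}$ for $-T\le t\le0$ and $\frac32\delta<\dist(X,E)<\frac52\delta$. Define
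\[
u:=u^{\rm in}\ \text{ where }\dist(X,E)<\tfrac52\delta,\qquad u:=u^{\rm out}\ \text{ where }\dist(X,E)>\tfrac32\delta.
\]
Then $u$ is a compactly supported solution, smooth on $([-T,0]\times\R^n)\setminus K$.

\emph{The rate.} Near $K$, the smooth function $h(X)-t$ vanishes at $s=0$. For $t<0$ this gives
\[
|t|\le h(X)-t\le Cs\le CR.
\]
By \eqref{eq:asym} and \eqref{eq:U}, $|u|\le CR^{-\alpha}\le C|t|^{-\alpha}$ near $K$. Elsewhere $u$ is bounded.

Now let $X_0\in E$ and fix $y=(0,X_0)$. Since $\nabla h(X_0)=0$, the point with normal coordinates $(s,x,y)$ has
\[
t=-s+O(R^2),\qquad X=X_0+x+O(R^2).
\]
For small $r>0$, use \eqref{eq:U} to pick $x$ with $|x|\le r$ and $|U(r,x)|\ge r^{-\alpha}$. There is $s=r+O(r^2)$ such that the point $(s,x,y)$ has $t=-r$. At this point $|X-X_0|\le2r$, and
\[
|u|\ge r^{-\alpha}-Cr^{1-\alpha}-Cr^{-\alpha/2}\ge\tfrac12r^{-\alpha}.
\]
Translating time by $T$ gives \eqref{eq:rate} and completes the proof. \qed

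\section{Stability}\label{sec:stab}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
We use the variable $s=1-t$, and we identify data at $t=0$ with data at $s=1$ by changing the sign of the second component. The notation is that of Section~\ref{sec:linear}, in case (a) or (b) of \eqref{eq:two} according as $n=d$ or $n>d$. Let $\mathbf u^\flat$ be $U[1]$ multiplied by a radial function in $C_c^\infty(\R^n)$ that equals $1$ on $B_2$.

(i) By Lemma~\ref{lem:LY} we can choose $\mu\in(-\alpha,0)$ such that $(m,\mu)$ is admissible. Put $\eta:=\mu+\alpha>0$. The function $U+w$ solves the equation on $D$ if and only if
\[
Lw=-\mathcal N(w),\qquad\mathcal N(w):=\sum_{q=2}^p\binom pqU^{p-q}w^q.
\]
Since $m>\frac{n+1}2$, the space $H^m(D')$ is an algebra. Moreover
\[
-\alpha(p-q)+q\mu=\mu-2+(q-1)\eta\ge\mu-2.
\]
Thus $\mathcal N$ is a bounded polynomial map from $X^{m,\mu}$ to $X^{m-1,\mu-2}$ that vanishes to second order at $0$. By Proposition~\ref{prop:inverse} and the analytic implicit function theorem, the equation
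\[
w=Hf-G_\mu\mathcal N(w)
\]
has, for small $f\in\HH_-$, a solution $w=w(f)$ that is analytic in $f$ and satisfies $\|w\|_{X^{m,\mu}}\le C\|f\|_m$. Its data are
\[
w[1]=f+\Phi(f),\qquad\Phi(f):=-\Gamma\mathcal N(w(f))\in\HH_+,\qquad\Phi(f)=O(\|f\|_m^2).
\]

For small $\mathbf g\in\HH^m(\R^n)$ define
\[
\Psi(\mathbf g):=\Pi(\mathbf g|_B)-\Phi\big((I-\Pi)(\mathbf g|_B)\big)\in\HH_+.
\]
Restriction to $B$ is surjective, so $D\Psi(0)$ is onto. For small $\eps>0$, the set
\[
\mathcal W:=\{\mathbf u^\flat+\mathbf g:\ \|\mathbf g\|_{\HH^m}<\eps,\ \Psi(\mathbf g)=0\}
\]
is therefore an analytic submanifold of codimension $\dim\HH_+$.

For data in $\mathcal W$, the solution on $D$ is $U+w$, where $|w|\le C\|\mathbf g\|_{\HH^m}R^\mu$. Since $R\ge s$ and $\mu<0$, this is the estimate in (i). By \eqref{eq:U}, the solution is unbounded in $\{|x|\le s\}$ as $s\to0$. Hence its lifespan is at most $1$.

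(ii) Let $n=d$. By Lemma~\ref{lem:radial}, the solution $u^\flat$ with data $\mathbf u^\flat$ is smooth on
\[
A:=\{0\le s\le1,\ s+|x|\ge\tfrac12\}.
\]
Extend $u^\flat|_A$ to a smooth, compactly supported function $\bar u$ on $[0,1]\times\R^d$. If $\eps$ is small, the problem
\[
\partial_s^2v-\Delta v+(\bar u+v)^p-\bar u^p=0,\qquad v[1]=\mathbf g,
\]
has a solution on the whole slab that is small in $\HH^m$. On $A$, the function $\bar u+v$ is then a bounded solution of \eqref{eq:nlw} with data $\mathbf u^\flat+\mathbf g$.

Both $A$ and $D$ contain the past cones of their points, so $\bar u+v=U+w$ on $A\cap D$. Their union is $([0,1]\times\R^d)\setminus\{0\}$. The solution thus exists for all $s>0$ and is bounded outside each neighborhood of the origin.

(iii) Let $\mathcal D\subset\HH^m(\R^n)$ be a dense subspace. Then $D\Psi(0)\mathcal D=\HH_+$, so there is a finite-dimensional subspace $\mathcal D_0\subset\mathcal D$ that $D\Psi(0)$ maps isomorphically onto $\HH_+$. Take $\mathbf v\in\mathcal D$ close to $\mathbf u^\flat$. The implicit function theorem gives a small $\mathbf v_0\in\mathcal D_0$ with $\Psi(\mathbf v+\mathbf v_0-\mathbf u^\flat)=0$. Then $\mathbf v+\mathbf v_0\in\mathcal D\cap\mathcal W$.
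\end{proof}

\appendix
\section{An upper bound for the singular set}\label{app}

For comparison with Theorem~\ref{thm:set}, we record what the usual $\eps$-regularity and packing argument gives at the self-similar rate. Here $p\ge3$ is any odd integer and $n>2+2\alpha$.

\begin{proposition}\label{prop:upper}
Let $u$ be a smooth solution of \eqref{eq:nlw} on $[0,T)\times\R^n$ with compactly supported data, and suppose that $\|u(t)\|_{L^\infty}\le A(T-t)^{-\alpha}$. Then, for $0<r\le T/2$, the blow-up set is covered by at most $Cr^{-(n-2-2\alpha)}$ balls of radius $4r$.
\end{proposition}

\begin{proof}
For $X_0\in\R^n$ and $0<r\le T/2$, let
\[
v^r(s,x):=r^\alpha u(T-rs,X_0+rx),\qquad f^r:=v^r[1]|_{B_2}.
\]
Then $|v^r|\le As^{-\alpha}$ for $0<s\le2$. Fix an integer $m>\frac n2+2$. We use the norms of Section~\ref{sec:linear} with $B=B_2$, and all constants are independent of $X_0$ and $r$.

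On $\{\frac12\le s\le1,\ |x|\le1+s\}$, Moser's inequality and Gronwall's lemma bound the $H^{m-1}$ norm of $v^r(s)^p$ by $C\|f^r\|_{m-1}$. The proof of \eqref{eq:LY}, with $\frac12$ in place of $\lambda$, then gives
\[
[f^{r/2}]_m\le\tfrac14[f^r]_m+C\|f^r\|_{m-1}.
\]
For $1\le s\le2$ the function $v^r$ is bounded, and by the equation $\partial_s^2v^r$ is bounded in $H^{-2}(B_2)$. Hence $f^r$ is bounded in $L^2\times H^{-2}(B_2)$. Ehrling's lemma gives $\|f^r\|_{m-1}\le\eps[f^r]_m+C_\eps$ for every $\eps>0$. Therefore
\[
[f^{r/2}]_m\le\tfrac12[f^r]_m+C.
\]
The data $f^r$ are bounded in $\HH^m(B_2)$ for $T/4\le r\le T/2$, so they are bounded for all $r\le T/2$.

Suppose that the energy of $f^r$ on $B_2$ is at most a small constant $\eps_1$. By interpolation, $f^r$ is small in $\HH^{m-1}(B_2)$. Small-data theory and finite speed of propagation then show that $v^r$ is bounded on $\{0<s\le1,\ |x|\le1+s\}$. Thus $X_0$ is not a blow-up point.

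It follows that at time $T-r$ the ball of radius $2r$ around each blow-up point carries energy at least $\eps_1r^{n-2-2\alpha}$. By conservation of energy, a maximal $4r$-separated subset of the blow-up set has at most $Cr^{-(n-2-2\alpha)}$ points.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} T. Buckmaster and J. Chen, \emph{Blowup for the defocusing septic complex-valued nonlinear wave equation in $\R^{4+1}$}, arXiv:2410.15619.

\bibitem{CIP} M. Cadiot, A. D. Ionescu and S. Palasek, \emph{Finite-time blow-up for the real-valued defocusing energy-supercritical NLW}, arXiv:2610.06678.

\bibitem{CMZ1} T. Cazenave, Y. Martel and L. Zhao, \emph{Solutions blowing up on any given compact set for the energy subcritical wave equation}, arXiv:1812.03949.

\bibitem{CMZ2} T. Cazenave, Y. Martel and L. Zhao, \emph{Solutions with prescribed local blow-up surface for the nonlinear wave equation}, arXiv:1904.03893.

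\bibitem{Do} R. Donninger, \emph{Spectral theory and self-similar blowup in wave equations}, Bull. Amer. Math. Soc. \textbf{61} (2024), no. 4.

\bibitem{GHW} I. Glogi\'c, D. Hilditch and D. Wallauch, \emph{Existence and stability of discretely self-similar blowup for a wave maps type equation}, preprint.

\bibitem{He} H. Hennion, \emph{Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens}, Proc. Amer. Math. Soc. \textbf{118} (1993), 627--634.

\bibitem{KaKe} I. Kadar and L. Kehrberger, \emph{A note on exterior stability of isolated singularity formation for nonlinear wave equations}, arXiv:2602.03963.

\bibitem{KaLi} I. Kadar and W. Li, \emph{Scattering and stability for ODE-type blow-up surfaces for focusing nonlinear wave equations}, arXiv:2602.02715.

\bibitem{KL} S. Kichenassamy and W. Littman, \emph{Blow-up surfaces for nonlinear wave equations, I}, Comm. Partial Differential Equations \textbf{18} (1993), 431--452.

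\bibitem{KV} R. Killip and M. Visan, \emph{Smooth solutions to the nonlinear wave equation can blow up on Cantor sets}, arXiv:1103.5257.

\bibitem{Ki} J. Kim, \emph{Self-similar blow up for energy supercritical semilinear wave equation}, arXiv:2211.13699.

\bibitem{KST} J. Krieger, W. Schlag and D. Tataru, \emph{Slow blow-up solutions for the $H^1(\R^3)$ critical focusing semilinear wave equation}, Duke Math. J. \textbf{147} (2009), 1--53.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, \emph{On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations}, Invent. Math. \textbf{227} (2022), 247--413.

\bibitem{NS} J. Nahas and S. Shahshahani, \emph{Blow up for critical wave equations on curved backgrounds}, arXiv:1303.1967.

\bibitem{RS} P. Rapha\"el and J. Szeftel, \emph{Standing ring blow up solutions to the $N$-dimensional quintic nonlinear Schr\"odinger equation}, Comm. Math. Phys. \textbf{290} (2009), 973--996.

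\bibitem{SWZ1} F. Shao, D. Wei and Z. Zhang, \emph{On blow-up for the supercritical defocusing nonlinear wave equation}, arXiv:2405.19674.

\bibitem{SWZ2} F. Shao, D. Wei and Z. Zhang, \emph{On blow-up for the supercritical defocusing nonlinear scalar wave equation}, arXiv:2610.19757.

\bibitem{So} C. D. Sogge, \emph{Lectures on Non-Linear Wave Equations}, second edition, International Press, 2008.

\bibitem{Ta} T. Tao, \emph{Finite-time blowup for a supercritical defocusing nonlinear wave system}, Anal. PDE \textbf{9} (2016), 1999--2030.

\end{thebibliography}

\end{document}
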